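\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}{\operatorname{tr.deg}}
\newcommand{\tp}{\operatorname{tp}}

\begin{document}

\title{The $N$-body problem is irreducible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Newtonian problem of $N\geq 3$ bodies, in the plane or in space and with arbitrary positive masses, is irreducible in the sense of Painlev\'e, Nishioka and Umemura. Along almost every solution, no mutual distance can be obtained from linear differential equations, abelian functions, and algebraic differential equations of order lower than that of the classically reduced system. Moreover, any number of these solutions are algebraically independent, after reduction, as soon as any two of them are. The proofs combine a model theoretic argument about multiply transitive binding groups with a calculation of the monodromy of widely separated bodies.
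\end{abstract}

\maketitle

\section{Introduction}
Fix $N\geq 3$, $\nu\in\{2,3\}$, and positive masses $m_1,\ldots,m_N$. The \emph{$N$-body problem in dimension $\nu$} is the system
\begin{equation}\label{newton}
\ddot q_i=\sum_{j\neq i} m_j\,\frac{q_j-q_i}{r_{ij}^3},\qquad r_{ij}^2=(q_i-q_j)\cdot(q_i-q_j),
\end{equation}
where $q_i\in\C^\nu$ and the dot product is bilinear. Solutions are taken to be holomorphic on a disc in the $t$-plane. After removing the center of mass, dividing by rotations, and fixing the energy and the length of the angular momentum, one is left with an autonomous system of order
\[
n=\begin{cases}4N-7&\text{if }\nu=2,\\ 6N-11&\text{if }\nu=3.\end{cases}
\]
Using a coordinate as the independent variable lowers the order to $n-1$. For three bodies in space this is the reduction of Lagrange and Jacobi, to orders $7$ and $6$.

Can the reduction be continued? Bruns \cite{Bruns} showed in 1887 that it cannot be continued by means of an algebraic first integral. But an equation with no first integral may still be solvable through linear equations, or through a succession of equations of lower order. Painlev\'e's notion of \emph{irreducibility} \cite{Stockholm}, made precise by Nishioka \cite{Nishioka} and Umemura \cite{Umemura}, excludes these possibilities too. As far as we know, the irreducibility of the $N$-body problem has not been established for any choice of masses, even for three bodies in the plane.

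Call a function \emph{$n$-reducible} if it belongs to the last term of a tower
\[
\C(t)=F_0\subset F_1\subset\cdots\subset F_s
\]
of differential fields of meromorphic functions on some disc, in which each step either
\begin{itemize}
\item has transcendence degree less than $n$, or
\item is strongly normal in the sense of Kolchin.
\end{itemize}
Steps of the first kind allow one to solve any algebraic differential equation of order less than $n$ whose coefficients have already been constructed. Steps of the second kind allow one to solve linear equations of any order and to substitute into abelian functions.

A solution of \eqref{newton} is \emph{general} if at some instant the coordinates of $q_i-q_N$ and $\dot q_i-\dot q_N$, for $i<N$, are algebraically independent over $\Q(m_1,\ldots,m_N)$. Almost every real initial condition, of either sign of the energy, gives a general solution. We write $F\langle r\rangle$ for the differential field generated by $r$ over $F$.

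\begin{mainthm}\label{main}
Let $r$ be one of the mutual distances along a general solution. For every differential field $F\supset\C(t)$ of meromorphic functions, $\td_F F\langle r\rangle$ is either $0$ or $n$, and it is $n$ when $F=\C(t)$. The function $r$ is not $n$-reducible.
\end{mainthm}

It follows that no tower as above contains all the coordinates of the bodies. Since $n\geq5$, this rules out, for instance, any formula built in this way from classical special functions and Painlev\'e transcendents. The system obtained by eliminating time is irreducible as well.

\begin{mainthm}\label{clock}
Let $x$ be a nonconstant function of the configuration which is rational over $\Q$ in the mutual distances, and let $r$ be a mutual distance which is not algebraic over $\C(x)$. Along a general solution, regard $r$ as a function of $x$. Then Theorem \ref{main} holds with $x$ in place of $t$ and $n-1$ in place of $n$.
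\end{mainthm}

One may take $x=r_{12}$ and $r=r_{13}$. We also show that no algebraic change of the variables and of the time element splits off a closed subsystem of order strictly between $1$ and $n$ (Corollary \ref{nosub}). Our last theorem concerns relations between several solutions.

\begin{mainthm}\label{pairs}
Let $r_1,\ldots,r_h$ be mutual distances along general solutions defined on a common disc. The masses, the number of bodies and the dimension may depend on the solution. If the fields $\C\langle r_1\rangle,\ldots,\C\langle r_h\rangle$ are pairwise algebraically independent over $\C$, then they are algebraically independent over $\C$.
\end{mainthm}

The plan of the proof comes from Freitag's theorem \cite{Freitag} that the independence of any four solutions of a difference equation implies the independence of any number. There one first shows that the semi-minimal analysis of the generic type has a single step. The type is then either minimal and locally modular, or almost internal to the fixed field. The second case is excluded because the independence of several solutions would make a binding group more transitive than it can be. For differential equations this argument is due to Freitag, Jaoui and Moosa \cite{FM,FJM3,FJM2}. Our contribution is to supply its two inputs for the $N$-body problem: the absence of intermediate differential fields, and the absence of first integrals depending on several solutions. We obtain every degree of generic transitivity, so a dimension count replaces the classification of finite simple groups used in \cite{Freitag}.

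\begin{rem}
Some hypothesis on the solution is necessary, as the homographic solutions of Euler and Lagrange show. We do not classify the exceptional solutions, nor the dependent pairs in Theorem \ref{pairs}. On the other hand, the proofs use nothing about the coupling constants $m_im_j$ except that they are nonzero. They apply unchanged to point charges, once the charges are added to the field over which general solutions are defined.
\end{rem}

\subsection{From scattering to transitivity}
Bodies which are far apart move almost freely. Along a free motion each $r_{ij}$ is the square root of a quadratic polynomial in $t$, so the Riemann surface of the motion has one end over $t=\infty$ for each choice of signs of these roots. Going around an end translates the positions, because of the logarithmic term in the asymptotics of the motion. To first order in the coupling, these translations commute and satisfy linear relations. To second order the relations fail, since the asymptotic velocities at two ends differ by Rutherford deflections. The failure is measured by Hamiltonians which have poles where the angular momentum of a pair of bodies has length zero. These poles give all the transitivity that we need.

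\subsection{Outline of the paper}
Section \ref{earlier} describes earlier work and the origins of our techniques. Section \ref{dcf} collects the model theory. Section \ref{monodromy} contains the monodromy calculation and the transitivity statements which follow from it. The three theorems are proved in Section \ref{proofs}.

\section{Celestial mechanics and irreducibility}\label{earlier}
Bruns' theorem says that the algebraic first integrals of the problem are algebraic functions of the classical ones. Painlev\'e \cite{Painleve} extended it to integrals which are algebraic only in the velocities, and Julliard-Tosel \cite{JT} gave a complete proof of Bruns' theorem for $N$ bodies. The expansion around free motion which we use is the one underlying these works.

Later results rest on the methods of Ziglin \cite{Ziglin} and of Morales-Ruiz and Ramis \cite{MR}, which study variational equations along a particular solution. Tsygvintsev \cite{Tsy} and Boucher and Weil \cite{BW} proved meromorphic non-integrability for the planar three-body problem. See \cite{MS,MPC} for more bodies. Casale \cite{Casale} showed that variational equations also obstruct integration by quadratures. Obstructions of this kind do not give irreducibility. The Airy equation, for example, cannot be solved by quadratures, but it is linear.

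Irreducibility has mostly been studied for the Painlev\'e equations, beginning with \cite{Nishioka,Umemura}. Nagloo and Pillay \cite{NP} related it to strong minimality. Bounds on the transitivity of binding groups were applied to Painlev\'e equations by Freitag and Nagloo \cite{FN} and to generic equations by DeVilbiss and Freitag \cite{DF}. Closest to our approach are Jaoui's papers on planar vector fields and three-dimensional Anosov flows \cite{Jaoui1,Jaoui2}, which combine orthogonality to the constants with a study of invariant foliations, and the work of Cantat and Loray \cite{CL}, who use nonlinear monodromy to exclude invariant foliations for the sixth Painlev\'e equation.

Several other ingredients are borrowed. Passing to leading terms of invariants is a device of Bruns and Ziglin, and Casale and Davy \cite{CD} prove a general specialization theorem for Galois groupoids. The first nonzero term of a perturbed monodromy map is a higher Melnikov function in the sense of Fran\c{c}oise \cite{Francoise} and Gavrilov \cite{Gavrilov}. The logarithmic term at infinity is Chazy's \cite{Chazy}, and scattering near infinity is studied in \cite{DMMY}.

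\section{Reviewing finite rank types in $DCF_0$}\label{dcf}
Let $\mc U$ be a large saturated differentially closed field of characteristic zero, with field of constants $\mc C$. In this section $k$ is an algebraically closed differential subfield, and $p=\tp(y/k)$ satisfies $0<\td_k k\langle y\rangle<\infty$. We write $p^{(h)}$ for the type of $h$ independent realizations of $p$. A general reference for the stability theory is \cite{Pillay}.

The type $p$ is \emph{minimal} if for every differential field $F\supset k$, the number $\td_F F\langle y\rangle$ is either $0$ or $\td_k k\langle y\rangle$. It is \emph{weakly orthogonal to $\mc C$} if $y$ is independent over $k$ from every tuple of constants, which is equivalent to $k\langle y\rangle\cap\mc C\subset k$. It is \emph{orthogonal to $\mc C$} if all its nonforking extensions are weakly orthogonal to $\mc C$. It is \emph{$\mc C$-internal} if $y\in F(\mc C)$ for some differential field $F\supset k$ independent from $y$ over $k$. A type orthogonal to $\mc C$ is orthogonal to every $\mc C$-internal type, and a strongly normal extension is generated by a realization of a $\mc C$-internal type.

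The first lemma combines \cite[Proposition 2.3]{MP} with the dichotomy theorem for minimal types \cite{HS,PZ}. See also \cite[Section 2]{FJM2}.

\begin{lem}\label{dichotomy}
Suppose that $y\in k\langle b\rangle^{alg}$ for every $b\in k\langle y\rangle^{alg}\setminus k$. Then either $p$ is minimal and orthogonal to $\mc C$, or $p$ is interalgebraic with a $\mc C$-internal type over $k$.
\end{lem}

\begin{lem}[{\cite[Chapter 7]{Pillay}, \cite{FM}}]\label{binding}
Suppose that $p$ is $\mc C$-internal. The permutations of $p(\mc U)$ induced by automorphisms fixing $k\cup\mc C$ pointwise form a definable group of finite Morley rank, acting definably. This group is transitive on $p^{(h)}(\mc U)$ whenever $p^{(h)}$ is weakly orthogonal to $\mc C$.
\end{lem}

This is the \emph{binding group} of $p$. A minimal type is \emph{trivial} if any pairwise independent set of its realizations is independent.

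\begin{lem}\label{trivial}
\begin{enumerate}
\item If $k\subset\mc C$ and $p$ is minimal and orthogonal to $\mc C$, then $p$ is trivial.
\item A pairwise independent set of realizations of possibly different trivial minimal types over $k$ is independent.
\end{enumerate}
\end{lem}

Part (1) is a consequence of the classification in \cite{HS}; see \cite{CFN,FJM3}. Part (2) is standard. It holds because nonorthogonal trivial minimal types over $k$ are interalgebraic over $k$ \cite[Chapter 2]{Pillay}.

Here is the form of the argument of \cite{Freitag,FJM3} which we use.

\begin{prop}\label{criterion}
Suppose that $p$ satisfies the hypothesis of Lemma \ref{dichotomy} and that every $p^{(h)}$ is weakly orthogonal to $\mc C$. Then $p$ is minimal and orthogonal to $\mc C$.
\end{prop}

\begin{proof}
Otherwise $p$ is interalgebraic with a $\mc C$-internal type $p_1$, and every $p_1^{(h)}$ is weakly orthogonal to $\mc C$. The binding group of $p_1$ is then transitive on $p_1^{(h)}(\mc U)$, which has rank at least $h$. This is impossible once $h$ exceeds the rank of the group.
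\end{proof}

\section{Monodromy at infinity}\label{monodromy}
Let $V=\{q\in(\C^\nu)^N:\sum m_iq_i=0\}$. The letters $a,a',c$ denote pairs of bodies. We put $q_{ij}=q_i-q_j$, and $q_a=q_{ij}$ if $a=\{i,j\}$ with $i<j$. The same notation is used for velocities. The phase space is
\[
P=\{(q,v,r): q,v\in V,\ r_a^2=q_a\cdot q_a\neq0\text{ for all }a\}.
\]
It is \'etale over $V\times V$. It is irreducible because the polynomials $q_a\cdot q_a$ are squarefree and pairwise coprime. Writing functions in terms of differences of positions and velocities, the Poisson bracket is
\[
\{f,f'\}=\sum_i\frac1{m_i}\left(\frac{\partial f}{\partial q_i}\cdot\frac{\partial f'}{\partial v_i}-\frac{\partial f}{\partial v_i}\cdot\frac{\partial f'}{\partial q_i}\right).
\]
Let $X_f=\{\,\cdot\,,f\}$. For covectors $\xi,\lambda$ we define $X_\lambda$ in the corresponding way and put $\{\xi,\lambda\}=\xi(X_\lambda)$. With $\mu_{ij}=-m_im_j$, set
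\[
U=\sum_a\frac{\mu_a}{r_a},\qquad H_\eps=\frac12\sum_i m_i\,v_i\cdot v_i+\eps U,\qquad M=\sum_i m_i\,q_i\wedge v_i,
\]
and $J=M\cdot M$. Thus \eqref{newton} is the flow of $H=H_1$, and $H_0$ generates the free motion. The components of $M$ generate the action of $G=SO_\nu(\C)$, whose Lie algebra we denote by $\g$. For $\eps\neq0$, the map
\[
\delta_\eps(q,v,r)=(q/\eps,v,r/\eps)
\]
carries $X_{H_\eps}$ to a constant multiple of $X_H$. It satisfies $H\circ\delta_\eps=H_\eps$ and $J\circ\delta_\eps=\eps^{-2}J$.

Fix a point $z^0=(q^0,v^0,r^0)$ of $P$ at which the following conditions hold. Each of them holds on a dense Zariski open set.
\begin{enumerate}
\item[(a)] The polynomials $Q_a(t)=(q_a+tv_a)\cdot(q_a+tv_a)$ have degree two, and their product has simple roots.
\item[(b)] For distinct $i,j,l$, the Gram determinant of $v_{ij},v_{il}$ is nonzero. If $\nu=3$, the vectors $q_{ij},v_{ij},v_{il}$ are linearly independent.
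\item[(c)] $J\neq0$, and every infinitesimal motion of $v$ in $V$ which preserves all $v_a\cdot v_a$ is an infinitesimal rotation.
\end{enumerate}
We work on a small neighborhood $\mc V$ of $z^0$, which we shrink when necessary. Choose square roots $|v_a|$ of $v_a\cdot v_a$ on $\mc V$, and define
\begin{gather*}
f_a=\frac1{|v_a|},\qquad \Lambda_a=(q_a\cdot q_a)(v_a\cdot v_a)-(q_a\cdot v_a)^2,\\
R_{aa'}=f_a\frac{\{\Lambda_a,f_{a'}\}}{\Lambda_a}+f_{a'}\frac{\{\Lambda_{a'},f_a\}}{\Lambda_{a'}}.
\end{gather*}
By (a), $\Lambda_a\neq0$ on $\mc V$. Call two pairs \emph{adjacent} if they have exactly one body in common. Let $\mc M$ be the finite set consisting of the vector fields $X_{f_a}$, and $X_{R_{aa'}}$ for adjacent $a,a'$.

By (a), the Riemann surface
\[
\Sigma=\{(t,r):r_a^2=Q_a(t)\neq0\text{ for all }a\}
\]
of the free motion through $z^0$ is connected. Let $\gamma$ be a loop in $\Sigma$ based at $(0,r^0)$. For $(z,\eps)$ near $(z^0,0)$, the solution of $X_{H_\eps}$ with value $z$ at $t=0$ can be continued along the projection of $\gamma$ to the $t$-plane. Denote its final value by $\Phi_\gamma(z,\eps)$. The germ $\Phi_\gamma$ is holomorphic and depends only on the homotopy class of $\gamma$. It preserves $H_\eps$ and $J$, and $\Phi_\gamma(z,0)=z$.

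\begin{lem}\label{melnikov}
For each $\eta\in\mc M$ there are a loop $\gamma$, a constant $\theta\neq0$ and $\kappa\in\{1,2\}$ such that
\[
\Phi_\gamma(z,\eps)=z+\eps^\kappa\,\theta\,\eta(z)+O(\eps^{\kappa+1}).
\]
\end{lem}

\begin{proof}
Put $q=b+tv$. In the variables $(b,v)$, which agree with $(q,v)$ at $t=0$, the motion has the time-dependent Hamiltonian $\eps U_t$, where $U_t=U(b+tv)$. In these variables $\Phi_\gamma$ is defined for open paths too, and is the identity at $\eps=0$. Write $X_t=X_{U_t}$. The pullback operators satisfy $\Phi^*_{\gamma\gamma'}=\Phi^*_\gamma\Phi^*_{\gamma'}$, and Picard iteration gives the Magnus expansion
\begin{gather*}
\log\Phi_\gamma^*=\eps A_1(\gamma)+\eps^2A_2(\gamma)+O(\eps^3),\\
A_1(\gamma)=\int_\gamma X_t\,dt,\qquad A_2(\gamma)=\frac12\iint_{t_1<t_2}[X_{t_1},X_{t_2}]\,dt_1\,dt_2,
\end{gather*}
where the order is taken along $\gamma$.

For each family of signs $\sigma=(\sigma_a)$ there is an end of $\Sigma$ at which $r_a\sim\sigma_a|v_a|t$. At this end, uniformly in $(b,v)$,
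\[
U_t=t^{-1}f_\sigma+O(t^{-2}),\qquad f_\sigma=\sum_a\sigma_a\mu_af_a.
\]
Let $\gamma_\sigma=\pi\omega\pi^{-1}$, where $\pi$ runs from the base point to the point $t=T\gg0$ of this end and $\omega$ is the circle $|t|=T$. Then $A_1(\omega)=\tau X_{f_\sigma}$, where $\tau=\oint dt/t$. On the circle $[X_{t_1},X_{t_2}]=O(T^{-3})$, so $A_2(\omega)=O(T^{-1})$. Conjugating by $\Phi_\pi^*$ gives
\begin{equation}\label{conj}
A_1(\gamma_\sigma)=\tau X_{f_\sigma},\qquad A_2(\gamma_\sigma)=\tau[A_1(\pi),X_{f_\sigma}]+O(T^{-1}).
\end{equation}

The field $A_1(\pi)$ has Hamiltonian $\sum_a\mu_a\int_\pi dt/r_a$. A primitive of $dt/r_a$ is $f_a\log(q_a\cdot v_a+|v_a|r_a)$, and
\[
(q_a\cdot v_a+|v_a|r_a)(q_a\cdot v_a-|v_a|r_a)=-\Lambda_a
\]
does not depend on $t$. So at $t=T$, up to a factor $1+O(T^{-1})$, the argument of the logarithm is $2|v_a|^2T$ if $\sigma_a=1$, and $-\Lambda_a/(2|v_a|^2T)$ if $\sigma_a=-1$. Let $I_a$ be a fixed branch of the primitive at the base point. Then
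\[
\int_\pi\frac{dt}{r_a}=\frac{1-\sigma_a}{2}\,f_a\log\Lambda_a-I_a+(\text{a function of $v$ and $T$})+O(T^{-1}).
\]
Functions of $v$ Poisson commute with $f_\sigma$, and $A_2(\gamma_\sigma)$ does not depend on $T$. Let $T\to\infty$ in \eqref{conj} and use $[X_f,X_{f'}]=-X_{\{f,f'\}}$. We find that $A_2(\gamma_\sigma)$ has Hamiltonian
\begin{equation}\label{second}
\frac\tau2\sum_{a,a'}\sigma_a\sigma_{a'}\mu_a\mu_{a'}\,f_a\{\log\Lambda_a,f_{a'}\}+(\text{a linear form in }\sigma).
\end{equation}

Now consider $\gamma=\prod_\sigma\gamma_\sigma^{\chi(\sigma)}$, in any order, with $\chi(\sigma)=\pm1$. The fields $A_1(\gamma_\sigma)$ commute. Hence the Baker--Campbell--Hausdorff formula gives
\[
A_\kappa(\gamma)=\sum_\sigma\chi(\sigma)A_\kappa(\gamma_\sigma)\qquad(\kappa=1,2).
\]
We use the orthogonality of characters of the group of signs. If $\chi(\sigma)=\sigma_a$, then $A_1(\gamma)$ is a nonzero multiple of $X_{f_a}$. If $\chi(\sigma)=\sigma_a\sigma_{a'}$ with $a\neq a'$, then $A_1(\gamma)=0$, and by \eqref{second} the field $A_2(\gamma)$ is a nonzero multiple of $X_{R_{aa'}}$.
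\end{proof}

\subsection{The poles of the second order terms}
As a quadratic form in $q_a$, the function $\Lambda_a$ has rank $\nu-1$ and kernel $\C v_a$. So
\[
\Lambda_a=(q_a\cdot e)^2\quad(\nu=2),\qquad \Lambda_a=(q_a\cdot e^+)(q_a\cdot e^-)\quad(\nu=3),
\]
where $e$, respectively $e^\pm$, is a basis of $v_a^\perp$ depending holomorphically on $v$. Let $\mc B_a$ be the set of these $\nu-1$ linear factors. For $\beta\in\mc B_a$, the bracket $g_{\beta,c}=\{\beta,f_c\}$ is a function of $v$. It vanishes unless $c$ is adjacent to $a$. For $\beta=q_{ij}\cdot e$ and $l\neq i,j$ we have
\begin{equation}\label{gformula}
g_{\beta,il}=-\frac{e\cdot v_{il}}{m_i}f_{il}^3,\qquad g_{\beta,jl}=\frac{e\cdot v_{jl}}{m_j}f_{jl}^3.
\end{equation}
Here $e\cdot v_{il}=e\cdot v_{jl}$, and this number is nonzero by (b). Therefore
\begin{equation}\label{ratio}
\frac{g_{\beta,il}}{g_{\beta,jl}}=-\frac{m_j}{m_i}\left(\frac{f_{il}}{f_{jl}}\right)^3.
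\end{equation}

For a tuple $s=(s_c)$ of complex numbers, let $\phi_s$ be the time one map of $\sum s_cX_{f_c}$. It fixes $v$ and adds to $q$ a function of $v$ which is homogeneous of degree $-2$. Put
\[
\beta_s=\beta\circ\phi_s=\beta+\sum_c s_c\,g_{\beta,c}.
\]
For adjacent $a,a'$ we obtain
\begin{equation}\label{poles}
R_{aa'}\circ\phi_s=\sum_{\beta\in\mc B_a\cup\mc B_{a'}}\frac{\psi_\beta(v)}{\beta_s},
\end{equation}
where $\psi_\beta=\frac{2}{\nu-1}f_ag_{\beta,a'}$ for $\beta\in\mc B_a$, and symmetrically for $\beta\in\mc B_{a'}$. The functions $\psi_\beta$ do not vanish on $\mc V$.

For fixed $z\in\mc V$, the equations $\beta_s(z)=0$ occurring in \eqref{poles} define \emph{distinct} affine hyperplanes in the space of parameters $s$. Indeed, the variable $s_a$ occurs in $\beta_s$ if $\beta\in\mc B_{a'}$ and does not occur if $\beta\in\mc B_a$. When $\nu=3$, the two elements of $\mc B_{ij}$ are distinguished by the ratios $(q_{ij}\cdot e^\pm)/(v_{il}\cdot e^\pm)$, which differ by (b).

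We need the following subspaces of $T_z^*P$. Let $A$ be the span of $dH_0$ and $dJ$, let $B$ be the annihilator of $\g z$, and let $B^0$ be the annihilator of $Z=\g z+\C X_{H_0}$. Then $A\subset B^0\subset B$, and by (b) and (c) the dimensions are $2$, $n+1$ and $n+2$. Finally, consider the nonempty affine subspaces
\[
S_\beta=\{d\beta_s(z):\ s\text{ satisfies }\beta_s(z)=0\},
\]
where the differential is taken with $s$ fixed. Let $S$ be the linear span of all the $S_\beta$.

\begin{lem}\label{span}
\begin{enumerate}
\item Let $i,j,l$ be distinct, $\beta\in\mc B_{ij}$ and $\beta'\in\mc B_{il}$. Then $\zeta=d\log(f_{il}/f_{jl})$ lies in the span of $S_\beta$, and $\{\lambda,\zeta\}\neq0$ for all $\lambda\in S_{\beta'}$.
\item $B^0=S+\C\,dJ$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The span of $S_\beta$ contains $\sum s_c\,dg_{\beta,c}$ whenever $\sum s_cg_{\beta,c}(z)=0$. So it contains $d\log(g_{\beta,il}/g_{\beta,jl})$, which equals $3\zeta$ by \eqref{ratio}. Since functions of $v$ commute and $g_{\beta',il}=0$, we have $\{\lambda,\zeta\}=-g_{\beta',jl}/f_{jl}$. This is nonzero by \eqref{gformula}.

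(2) Let $\Delta=v\,\partial_v-2q\,\partial_q$. The map $\phi_s$ commutes with $\g$, $X_{H_0}$ and $\Delta$. So $\Lambda_a\circ\phi_s$ is killed by $\g$ and $X_{H_0}$, and is an eigenfunction of $\Delta$. These vector fields are therefore tangent to each component $\{\beta_s=0\}$ of its zero set. Thus $S$ annihilates $Z+\C\Delta$.

Conversely, suppose that $S$ annihilates a vector $(\dot q,\dot v)$. By (1), all the ratios $f_a/f_{a'}$ are stationary along this vector. After subtracting a multiple of $\Delta$, all the $f_a$ are stationary. By (c), after subtracting an element of $\g z$ we have $\dot v=0$. Now $\dot q_a\cdot e=0$ for all $e\in v_a^\perp$, so $\dot q_a=u_av_a$ for some scalars $u_a$. Since $v_{ij}$ and $v_{jl}$ are linearly independent, the relation $\dot q_{ij}+\dot q_{jl}=\dot q_{il}$ forces $u_{ij}=u_{jl}=u_{il}$. So the vector is a multiple of $X_{H_0}$.

The annihilator of $S$ is therefore $Z+\C\Delta$. As $dJ$ kills $Z$ and $dJ(\Delta)=-2J\neq0$, the annihilator of $S+\C\,dJ$ is $Z$.
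\end{proof}

\subsection{Primitivity and multiple transitivity}
We write $\mc L$ for the Lie derivative.

\begin{lem}\label{primitive}
Let $\mc E$ be a holomorphic subbundle of $T^*P$ over an open subset of $\mc V$, with $A\subset\mc E\subset B$. If $\mc E$ is invariant under $\mc M$, then its rank is $2$ or at least $n+1$.
\end{lem}

\begin{proof}
Fix a point $z$, a local section $\xi$ of $\mc E$, and $\beta\in\mc B_a$. Choose $a'$ adjacent to $a$, and let $\eta_s$ be the Hamiltonian field of \eqref{poles}. For small $s$, the bundle $\mc E$ is invariant near $z$ under the symplectic map $\phi_s$, and hence under $\eta_s$. So $(\mc L_{\eta_s}\xi)(z)\in\mc E_z$. This covector is a rational function of $s$, so the inclusion holds wherever it is defined.

Using $\mc L_{uX}\xi=u\,\mc L_X\xi+\xi(X)\,du$, we see that near a general point of the hyperplane $\beta_s(z)=0$,
\[
(\mc L_{\eta_s}\xi)(z)=\frac{2\psi_\beta\,\xi(X_{\beta_s})\,d\beta_s}{\beta_s^3}+O(\beta_s^{-2}).
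\]
The other terms of \eqref{poles} contribute no pole, because the hyperplanes are distinct. We conclude that
\[
\{\xi,\lambda\}\,\lambda\in\mc E_z\qquad\text{for all }\xi\in\mc E_z,\ \lambda\in S_\beta.
\]
If $\{\xi,\lambda\}\neq0$ for one $\lambda\in S_\beta$, the same is true on a dense subset of $S_\beta$. So for each $\beta$, either $S_\beta\subset\mc E_z$ or $\{\mc E_z,S_\beta\}=0$. By Lemma \ref{span}(1), the first alternative passes from $\beta\in\mc B_a$ to every $\beta'\in\mc B_{a'}$ with $a'$ adjacent to $a$. Since $N\geq3$, it holds for all $\beta$ or for none.

If it holds for all $\beta$, then $\mc E_z\supset S+\C\,dJ=B^0$. Suppose that it holds for none, and let $\xi\in\mc E_z$. We have $\{\xi,S\}=0$. Also $\{\xi,dJ\}=0$, because $X_J\in\g z$. Thus $B^0$ annihilates $X_\xi$, that is, $X_\xi\in Z$. Equivalently, $\xi=u_0\,dH_0+u\cdot dM$ for some $u_0$ and $u$. Since $\xi$ kills $\g z$, the vector $u$ is proportional to $M$ (this is automatic if $\nu=2$). So $\xi\in A$.
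\end{proof}

\begin{lem}\label{multiple}
Let $h\geq1$, and let $\mc Y_0\subset\mc V^h$ be the manifold of tuples whose entries have the same values of $H_0$ and of $J$. Let $F$ be a holomorphic function on an open subset of $\mc Y_0$ which is killed by $\g^h$ and by the diagonal action of each element of $\mc M$. Then $F$ is locally a function of $H_0$ and $J$.
\end{lem}

\begin{proof}
The vectors $X_\lambda$ with $\lambda\in B^0$ fill out $\ker dH_0\cap\ker dM$. In particular they are tangent to the level sets of $(H_0,J)$. By Lemma \ref{span}(1), the function $f_{il}/f_{jl}$ is therefore nowhere locally constant on these level sets. So at a general point $(z_1,\ldots,z_h)$ of $\mc Y_0$, each ratio \eqref{ratio} takes different values at the different $z_\alpha$. Together with the observation following \eqref{poles}, this shows that for adjacent $a,a'$ the hyperplanes
\[
\beta_s(z_\alpha)=0\qquad(\beta\in\mc B_a\cup\mc B_{a'},\ 1\leq\alpha\leq h)
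\]
are all distinct.

Let $d_\alpha F$ be the differential of $F$ along the level set in the $\alpha$-th factor, and let $\eta_s$ be as in the previous proof. This field is tangent to the level sets, and
\[
\sum_\alpha d_\alpha F(\eta_s(z_\alpha))=0
\]
for small $s$, hence identically in $s$. The coefficient of the double pole along $\beta_s(z_\alpha)=0$ is $-\psi_\beta\,d_\alpha F(X_{\beta_s})$. So $d_\alpha F$ kills $X_\lambda$ for every $\lambda\in S$. It also kills $\g z_\alpha$, which contains $X_J$. By Lemma \ref{span}(2), it kills
\[
(\ker dH_0\cap\ker dM)+\g z_\alpha=\ker dH_0\cap\ker dJ.
\]
The equality holds because $G$ is locally transitive on the angular momenta with a given nonzero value of $J$. Thus $d_\alpha F=0$ for all $\alpha$.
\end{proof}

\section{Minimality of the reduced problem}\label{proofs}
Throughout this section $D=X_H$ and $K=\C(P)^G$. We put $L=K^{alg}$ and $k=\C(H,J)^{alg}\subset L$. The derivation $D$ acts on $L$ and vanishes on $k$, and $\td_kL=n\geq5$. We begin with the first input to Proposition \ref{criterion}.

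\begin{prop}\label{forms}
A nonzero $L$-subspace of $\Omega_{L/k}$ which is stable under $\mc L_D$ has dimension at least $n-1$.
\end{prop}

\begin{proof}
Suppose that the subspace has dimension $e$. Take its preimage in $\Omega_{L/\C}$ and extend scalars to $\C(P)^{alg}$. We get an $\mc L_D$-stable space of $1$-forms of dimension $e+2$, which contains $dH$ and $dJ$ and kills $\g$. This space is a $\C(P)^{alg}$-point of the Grassmann bundle $\mathrm{Gr}=\mathrm{Gr}_{e+2}(T^*P)$. Its Zariski closure $W$ is irreducible of dimension $\dim P$. The natural lift of $D$ to $\mathrm{Gr}$ is a regular vector field tangent to $W$, so its flow preserves $W$.

For $\eps\neq0$ let $W_\eps=\delta_\eps^*W$. This set is preserved by the lifted flow of $X_{H_\eps}$. Let $\mc W$ be the closure of $\bigcup_{\eps\neq0}W_\eps\times\{\eps\}$ in $\mathrm{Gr}\times\C$, and let $W_0$ be its fiber over $0$. Then $\dim W_0\leq\dim P$, and $W_0$ maps onto $P$ because $\mathrm{Gr}\to P$ is proper. So $W_0$ is a finite covering over a dense Zariski open subset of $P$. Choose $z^0$ in this subset. Over $\mc V$, the set $W_0$ is a finite disjoint union of graphs of holomorphic subbundles. Every subspace in $W_\eps$ contains $dH_\eps$ and $dJ$ and kills $\g$. Hence these subbundles lie between $A$ and $B$.

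We claim that they are invariant under each $\eta\in\mc M$. Take $\gamma,\theta,\kappa$ from Lemma \ref{melnikov}. The lift $\widetilde\Phi_\eps$ of $\Phi_\gamma(\cdot,\eps)$ to $\mathrm{Gr}$ preserves $W_\eps$. In local coordinates it has the form
\[
\mathrm{id}+\eps^\kappa\theta\widetilde\eta+O(\eps^{\kappa+1}),
\]
where $\widetilde\eta$ is the lift of $\eta$. Let $w\in W_0$ lie over $\mc V$. A holomorphic arc in $\mc W$ through $(w,0)$, not contained in the special fiber, provides points $w_\eps\in W_\eps$ which tend to $w$ as $\eps\to0^+$. By the convergence of Euler's method, for small $u>0$,
\[
\widetilde\Phi_\eps^{\,\lfloor u/\eps^\kappa\rfloor}(w_\eps)\longrightarrow\exp(u\theta\widetilde\eta)(w).
\]
The limit lies in $W_0$. So $\widetilde\eta$ is tangent to $W_0$, which proves the claim. Lemma \ref{primitive} now gives $e=0$ or $e\geq n-1$.
\end{proof}

\begin{cor}\label{nosub}
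Let $u\in L^\times$, and let $E$ be a field with $k\subsetneq E\subset L$ which is stable under $uD$. Then $\td_kE$ is $1$ or $n$. If $u=1$, it is $n$.
\end{cor}

\begin{proof}
If $b\in L\setminus k$ and $Db=0$, then $db$ spans an $\mc L_D$-stable line, contrary to Proposition \ref{forms}. So $D$ does not vanish on $E$. The space $\mc E=L\,dE\subset\Omega_{L/k}$ has dimension $\td_kE$ and is stable under $\mc L_{uD}$. The forms in $\mc E$ which kill $D$ make up a hyperplane of $\mc E$, also stable under $\mc L_{uD}$. On these forms $\mc L_{uD}=u\mc L_D$. By Proposition \ref{forms}, the hyperplane has dimension $0$ or $n-1$. If $u=1$, then $\mc E$ itself is $\mc L_D$-stable, so it is not a line.
\end{proof}

We treat the two choices of independent variable together. Let $x$ be as in Theorem \ref{clock}, and consider the cases
\begin{align*}
&\text{(I)} && D'=D, && \varpi=(H,J),\\
&\text{(II)} && D'=D/Dx, && \varpi=(H,J,x).
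\end{align*}
In each case let $k'=\C(\varpi)^{alg}\subset L$. Let $y$ be a tuple which generates $K$ over $\C$, and let $p$ be the type of $y$ over $k'$ for the derivation $D'$. The second input is a form of Bruns' theorem for several solutions at once.

\begin{prop}\label{powers}
In both cases, $p^{(h)}$ is weakly orthogonal to $\mc C$ for every $h$.
\end{prop}

\begin{proof}
Restrict $\varpi$ to the open subset of $P$ where it is a submersion. Its $h$-fold fiber power is then smooth. Let $Y$ be the component which contains the diagonal. A generic point of $Y$ consists of $h$ independent generic points of one geometric component of the generic fiber of $\varpi$. So the copies $y_1,\ldots,y_h\in\C(Y)$ of $y$ realize $p^{(h)}$ for the diagonal derivation.

Suppose that $k'(y_1,\ldots,y_h)$ contains a constant which is not in $k'$. The coefficients of its minimal polynomial over $\C(y_1,\ldots,y_h)$ are constants, and one of them is transcendental over $\C(\varpi)$. We obtain a $G^h$-invariant rational first integral $F$ on $Y$ which is transcendental over $\C(H,J)$.

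Let $\mc Y$ be a small neighborhood of $(z^0,\ldots,z^0,0)$ in the manifold of tuples $(z_1,\ldots,z_h,\eps)$ for which all the $z_\alpha$ have the same values of $H_\eps$ and of $J$. We construct a meromorphic function $\widetilde F$ on $\mc Y$ such that
\begin{enumerate}
\item[(i)] $\widetilde F$ is invariant under $\g^h$ and under the diagonal action of $\Phi_\gamma$, for each of the finitely many loops chosen in Lemma \ref{melnikov};
\item[(ii)] $\widetilde F$ is not a function of $\eps,H_\eps,J$.
\end{enumerate}

In case (I), take $\widetilde F=F(\delta_\eps z_1,\ldots,\delta_\eps z_h)$. This is rational in $\eps$ and the coordinates. For fixed $\eps\neq0$ it is a first integral of the diagonal flow of $X_{H_\eps}$, independent of $H_\eps$ and $J$. So (i) and (ii) hold.

In case (II), choose the integer $\rho$ for which $x_\eps=\eps^\rho\,x\circ\delta_\eps$ has a nonzero limit $x_0$ as $\eps\to0$. Thus $x_0$ is the leading homogeneous part of $x$. Subtracting a constant from $x$ if necessary, we may assume that $x_0$ is nonconstant. It depends only on the positions, so $X_{H_0}x_0\neq0$. Choose $z^0$ so that $x_\eps$ is regular at $(z^0,0)$ and $X_{H_0}x_0$ does not vanish at $z^0$. These two conditions then fail at only finitely many points of $\Sigma$, and we move our loops off those points. Given a point of $\mc Y$, slide each $z_\alpha$ along its $X_{H_\eps}$-trajectory to the nearby point $z_\alpha'$ at which $x_\eps(z'_\alpha)=x_\eps(z_1)$. This is a holomorphic submersion onto the submanifold of $\mc Y$ where the values of $x_\eps$ agree. Hence
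\[
\widetilde F=F(\delta_\eps z_1',\ldots,\delta_\eps z_h')
\]
is meromorphic, is $\g^h$-invariant, and satisfies (ii). Now continue the first solution along $\gamma$, and continue the others so that the values of $x_\eps$ remain equal. This is possible near $(z^0,\ldots,z^0,0)$ by the choice of $\gamma$. The function $F\circ\delta_\eps$ stays constant, and the final tuple is the one obtained by sliding the points $\Phi_\gamma(z_\alpha,\eps)$. This gives (i).

In either case choose coordinates $(\eps,H_\eps,J,w)$ on $\mc Y$, where $w$ is a tuple. Near a general point of $\mc Y_0=\{\eps=0\}$ there is a Laurent expansion
\[
\widetilde F=\sum_{j\geq j_0}\eps^jF_j(H_\eps,J,w).
\]
By (ii), there is a least $i$ such that $F_i$ depends on $w$. The function
\[
\eps^{-i}\Big(\widetilde F-\sum_{j<i}\eps^jF_j\Big)
\]
is holomorphic and restricts to $F_i$ on $\mc Y_0$. It still satisfies (i), because $\eps$, $H_\eps$ and $J$ do. Compare the terms of order $\eps^\kappa$ in its invariance under $\Phi_\gamma$. By Lemma \ref{melnikov}, the diagonal action of each $\eta\in\mc M$ kills $F_i$. So does $\g^h$. This contradicts Lemma \ref{multiple}.
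\end{proof}

\begin{thm}\label{minimal}
In both cases $p$ is minimal and orthogonal to $\mc C$. In case \textup{(I)} it is trivial.
\end{thm}

\begin{proof}
Let $b\in L\setminus k'$ and $E=k'\langle b\rangle$. In case (I), Corollary \ref{nosub} gives $\td_kE=n$. In case (II) we have $\td_kE\geq2$, and the corollary gives the same conclusion. So $y\in E^{alg}$. Now apply Propositions \ref{powers} and \ref{criterion}. In case (I) the field $k'$ consists of constants, so Lemma \ref{trivial}(1) applies.
\end{proof}

\subsection{Translation back to solutions}
Let $k_0=\Q(m_1,\ldots,m_N)^{alg}$. The variety $P$, the derivation $D'$ and the map $\varpi$ are defined over $k_0$, and we may take $y$ to generate $k_0(P)^G$ over $k_0$. Then $p$ is the nonforking extension of $\tp(y/k_0(\varpi)^{alg})$. So Theorem \ref{minimal} holds for the latter type as well.

Evaluation along a general solution embeds $(k_0(P),D')$ in a field of meromorphic functions, with derivation $d/dt$ in case (I) and $d/dx$ in case (II). We view this field inside $\mc U$, and write $\bar y$ and $\bar\varpi$ for the images of $y$ and $\varpi$. Then $\tp(\bar y/k_0(\bar\varpi)^{alg})$ has the properties listed in Theorem \ref{minimal}. Its transcendence degree $n'$ is $n$ in case (I) and $n-1$ in case (II).

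\begin{proof}[Proof of Theorems \ref{main} and \ref{clock}]
Let $F_0$ be $\C(t)$ in case (I) and $\C(x)$ in case (II). By orthogonality to $\mc C$, the tuple $\bar y$ is independent from $F_0$ over $k_0(\bar\varpi)$. For a fixed generic configuration, $H$ and $J$ are independent functions of the velocities. So the distance $r$ is not algebraic over $k_0(\bar\varpi)$. By minimality, $\bar y$ is algebraic over $k_0(\bar\varpi)\langle r\rangle$. Consequently $\td_FF\langle r\rangle=\td_FF(\bar y)$ for every differential field $F\supset F_0$. This number is $0$ or $n'$, and it is $n'$ for $F=F_0$.

Suppose that $r$ is $n'$-reducible, and let $F_i$ be the first field of the tower over which $\bar y$ is algebraic. Then $i>0$ and $\td_{F_{i-1}}F_{i-1}(\bar y)=n'$. So $F_i/F_{i-1}$ has transcendence degree at least $n'$, and must be strongly normal. But $\tp(\bar y/F_{i-1}^{alg})$ is a nonforking extension of a type orthogonal to $\mc C$. Hence $\bar y$ is independent from $F_i$ over $F_{i-1}$, a contradiction.
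\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}]
Each $r_\alpha$ is interalgebraic over $\C$, in the sense of differential fields, with the corresponding tuple $\bar y_\alpha$. The types $\tp(\bar y_\alpha/\C)$ are minimal and trivial by Theorem \ref{minimal}. Apply Lemma \ref{trivial}(2).
\end{proof}

\subsection{Further work}
Theorem \ref{pairs} reduces the algebraic relations between general solutions to relations between two of them. One expects the latter to come from the evident symmetries of \eqref{newton}, such as permutations of equal masses. Our degeneration does not prove this, since an algebraic correspondence need not send widely separated bodies to widely separated bodies.

Is the reduced system irreducible on every level set with nonzero energy and nonzero angular momentum? The map $\delta_\eps$ changes the scale invariant $HJ$, so the argument above applies only to generic values of it. More ambitiously, one would like a list of all the solutions for which Theorem \ref{main} fails.

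\end{document}
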